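# Integral higher elliptic genera and complex bordism modulo flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borisov and Libgober proved that higher elliptic genera, which are rational homology classes of $B\pi$, are invariant under K-equivalence. We prove this with torsion included: in the integral K-homology of $B\pi$, in integral elliptic homology, and in every complex oriented theory of finite height whose genus is invariant under classical flops. We also prove the theorems of Totaro and Wang over $\mathbb Z$: classical flops and K-equivalences generate the same ideal of $MU_*$, namely the kernel of the complex elliptic genus.

## 1. Introduction

Varieties are smooth, connected and projective over $\mathbb C$, unless said otherwise. Let $S$ be a CW complex. Continuous maps $f:X\to S$ and $f':X'\to S$ are *K-equivalent over $S$* if there are birational morphisms $g:Y\to X$ and $g':Y\to X'$ with $g^*K_X\sim g'^*K_{X'}$ and $fg\simeq f'g'$. Birational morphisms preserve $\pi=\pi_1$, so K-equivalent varieties are K-equivalent over $B\pi$.

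Write $L=MU_*$, graded by complex dimension. A *classical flop* relates the two small resolutions of a variety that, along its singular locus, is locally a threefold node times a smooth variety [T]. Let $I\subset I_K\subset L$ be the ideals generated by the differences $[X]-[X']$ of classical flops and of K-equivalences, respectively. Let $\varphi$ be the Krichever–Höhn complex elliptic genus ([H]; see §2).

### Known results

* Borisov and Libgober [BL2, Theorem 1.6], building on [BL1], proved that the image of the elliptic class in $H_*(B\pi;\mathbb Q)$ is invariant under K-equivalence.
* Block and Weinberger [BW] proved an integral statement for the Todd class: the Dolbeault class in $K_0(B\pi)$ is a birational invariant.
* Totaro [T] and Wang [W] proved $I\otimes\mathbb Q=I_K\otimes \mathbb Q=\ker\varphi\otimes\mathbb Q$. Totaro also proved the flop statement for $MSU_*[1/2]$. Levine, Yang and Zhao [LYZ] extended the rational flop statement to perfect fields, and constructed the associated elliptic theory with $2$ inverted.
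* Bauer and Yamashita [BY] proved that the topological elliptic genus of $SU$-manifolds is invariant under $SU$-flops. Satriano and Sundbo [SS] proved that K-equivalent varieties have isomorphic integral cohomology groups. Neither result concerns higher genera.

### New results

Say that a commutative $L$-algebra $A$ has *finite height* if its formal group law has finite height over every residue field of positive characteristic. Examples are all $\mathbb Q$-algebras and the coefficient rings of K-theory, of periodic elliptic homology theories and of Morava K-theories. In §2 we define a Weierstrass cubic over $L$. Let $c_4\in L_4$ and $\Delta\in L_{12}$ be its usual invariants.

**Theorem A.** *Let $X,X'$ be $n$-folds that are K-equivalent over $S$. Put $\delta=[X\to S]-[X'\to S]\in MU_{2n}(S)$.*

1. *If $A$ has finite height and $L\to A$ kills $I$, then $\delta=0$ in $MU_*(S)\otimes_LA$.*
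2. *For some $N$, the classes $(n!)^N\delta$, $c_4^N\delta$ and $\Delta^N\delta$ all lie in $I\cdot MU_*(S)$.*
3. *If $MU_{\rm even}(S)$ has flat dimension at most $2$ over $L$, then $\delta\in I\cdot MU_*(S)$. This applies whenever every integral homology class of $S$ is represented by a stably complex manifold, for example if $H_*(S;\mathbb Z)$ is torsion-free or $S=B(\mathbb Z^r\times\mathbb Z/m)$.*

Killing $I$ is necessary in (1), as the case $S=\mathrm{pt}$ shows. So (1) determines exactly which complex oriented theories of finite height have K-equivalence invariant fundamental classes.

**Theorem B.** *In $MU_*$, with no prime inverted, $I=I_K=\ker\varphi$. In particular $MU_*/I$ is torsion-free.*

For the next statement put
$$\mathcal{ELL}_X=\bigotimes_{k\ge1}\Lambda_{-yq^{k-1}}T_X^*\otimes\Lambda_{-y^{-1}q^k}T_X\otimes S_{q^k}T_X^*\otimes S_{q^k}T_X .$$

**Corollary C.**

1. *For every $j\in\mathbb Z$, the class $f_*\big((\mathcal{ELL}_X\otimes K_X^{j})\cap[X]_K\big)\in K_0(S)[y^{\pm1}][[q]]$ is invariant under K-equivalence over $S$.*
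2. *The functor $\mathrm{Ell}_*(S)=MU_*(S)\otimes_L(L/I)[\Delta^{-1}]$ is a homology theory, and $[X\to S]\in \mathrm{Ell}_{2n}(S)$ is invariant under K-equivalence over $S$. In particular, all projective crepant resolutions of a singular projective Gorenstein variety $W$ define the same class in $\mathrm{Ell}_{*}(W)$.*

The Chern character of (1), for $S=B\pi$, gives the Borisov–Libgober invariance theorem. Part (2) sees classes that rational homology and K-homology both miss (§6).

I do not know whether the hypothesis in Theorem A(3) can be dropped. The orbifold variant in [BL2] is not treated here.

The change of variables formula of [W, BL1] has denominators, which are division polynomials. We lift the formula to bordism in §3. The main work is to cancel the denominators in the presence of torsion (§5). This requires the integral structure of $L/I$ (§4).

## 2. The genus and an integral cubic

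Let $\sigma,\zeta,\wp$ be the Weierstrass functions of a lattice with oriented basis $\omega_1,\omega_2$. Let $\mathcal M$ be the field of meromorphic functions of $(\omega_1,\omega_2,z,\kappa)$. For rational $w>0$ put
$$\Phi_w(x)=e^{w\kappa x}\frac{\sigma(x+wz)}{\sigma(x)\sigma(wz)}=\frac1x\exp\Big(\beta_wx-\tfrac12\wp(wz)x^2+\cdots\Big),\qquad \beta_w=w\kappa+\zeta(wz).$$
The genus $\varphi:L\to\mathcal M$ has characteristic series $x\Phi_1(x)$. Put $R=\varphi(L)$. This is a domain of characteristic $0$. It is graded, because $\varphi(L_n)$ has weight $-n$ under rescaling of $(\omega_1,\omega_2,z,\kappa^{-1})$.

If $w=w_1+\dots+w_c$, then $\Phi_w(t)\prod_l\Phi_{w_l}(x_l-t)$ is an elliptic function of $t$. Its residues sum to zero, which gives the classical identity
$$\sum_{j=1}^c\Phi_w(x_j)\prod_{l\ne j}\Phi_{w_l}(x_l-x_j)=\prod_{l=1}^c\Phi_{w_l}(x_l).\tag{1}$$

Let $F$ be the universal formal group law over $L$, with coordinate $u$, formal inverse $\bar u$ and logarithm $x$. The derivation $'=d/dx$ preserves $L((u))$. Put $\Phi=1/u$, so that $\varphi$ sends $\Phi$ to $\Phi_1$. Define elements of $L((u))$ by
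$$\xi=-\frac1{u\bar u}=-\Phi(x)\Phi(-x)=u^{-2}+\cdots,\qquad \eta=\xi\,\Phi'/\Phi=-u^{-3}+\cdots .$$
Comparing polar terms one at a time gives unique $a_i\in L_i$, $1\le i\le4$, with
$$\eta^2+a_1\xi\eta+a_3\eta-\xi^3-a_2\xi^2-a_4\xi\in u^{-1}L[[u]].\tag{2}$$
Let $C$ be the Weierstrass cubic with these coefficients and $a_6=0$, marked by the point $(0,0)$. As usual, $b_2=a_1^2+4a_2$ and $b_4=a_1a_3+2a_4$. We use the same letters for the images in $R$. (For related integral forms of Krichever's genus see [BB, BU].)

**Lemma 2.1.** *The elements $a_1,\dots,a_4\in R$ are algebraically independent. Over $R$, the law $F$ is strictly isomorphic to the formal group law of $C$.*

*Proof.* The addition formulas for $\sigma$ and $\zeta$ give, over $R$,
$$\xi=\wp(x)-\wp(z),\qquad \eta=\beta_1\xi+\tfrac12\big(\wp'(x)-\wp'(z)\big).$$
Also $\wp'(x)^2=4\xi^3+12\wp(z)\xi^2+2\wp''(z)\xi+\wp'(z)^2$. Hence the expression (2) vanishes over $R$, and
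$$a_1=-2\beta_1,\qquad b_2=12\wp(z),\qquad a_3=\wp'(z),\qquad b_4=\wp''(z).$$
The field generated by these contains the four independent functions $g_2,g_3,\wp(z),\beta_1$, which proves the first claim.

The standard parameter on $C$ is $-\xi/\eta\in u+u^2R[[u]]$. The invariant differential is $d\xi/(2\eta+a_1\xi+a_3)=dx$. So both laws have logarithm $x$. ∎

For integers $w\ge1$ put $\psi_w=\sigma(wz)/\sigma(z)^{w^2}$. Up to sign, this is the $w$-th division polynomial of $C$ evaluated at $(0,0)$. Thus $\psi_w\in\mathbb Z[a_1,\dots,a_4]$. On a smooth fibre of any characteristic, $\psi_w$ vanishes exactly when $(0,0)$ is $w$-torsion [Si]. Put
$$R'=R[\psi_2^{-1},\psi_3^{-1},\dots],\qquad \rho_w(u)=\Phi_w/\Phi_1=u\Phi_w\in1+u\mathcal M[[u]].$$

**Lemma 2.2.** *For every integer $w\ge1$ we have $\rho_w\in R'[[u]]$.*

*Proof.* We have $\rho_1=1$. The addition formula for $\sigma$ gives
$$\wp'(z)\,\Phi_2=\Phi_1^2\big(\wp(x+z)-\wp(z)\big)=\Phi_1^2\big(\xi-(\Phi_1'/\Phi_1)'\big),$$
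and $\wp'(z)=-\psi_2$. This settles $w=2$.

For $w\geq 2$ we have
$$\Phi_1\Phi_w'-\Phi_1'\Phi_w-(\beta_w-\beta_1)\Phi_1\Phi_w=\big(\wp(z)-\wp(wz)\big)\Phi_{w+1}.$$
Indeed, the left side has a simple pole at $0$ with residue $\wp(z)-\wp(wz)$. Its quotient by $\Phi_{w+1}$ is elliptic with at most one simple pole, hence constant.

Now $\wp(z)-\wp(wz)=\psi_{w-1}\psi_{w+1}/\psi_w^2$ is a unit of $R'$, and $\beta_w-\beta_1$ is the coefficient of $u$ in $\rho_w$. The lemma follows by induction. ∎

## 3. Change of variables in bordism

Fix $\Gamma=\frac1m\mathbb Z_{>0}$ and a subring $A\subset\mathcal M$ containing $R$ and the coefficients of $\rho_w$ for all $w\in\Gamma$. Only the case $m=1$, $A=R'$ is needed later.

Put $h^*(V)=MU^*(V)\otimes_LA$. It inherits Chern classes, push-forwards and the projection formula from $MU^*$. No exactness property is used.

A *pair* is a variety $V$ with a divisor $B=\sum(1-w_j)D_j$, where $w_j\in\Gamma$ and $\sum D_j$ has simple normal crossings. Define
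$$\mathcal E(V,B)=\prod_j\rho_{w_j}(d_j)\in h^*(V),\qquad d_j=c_1^{MU}(\mathcal O(D_j)).$$
Components with $w_j=1$ do not affect this class. The following proposition lifts the formula of Wang and Borisov–Libgober, and the proof follows their strategy.

**Proposition 3.1.** *Let $g:(Y,B_Y)\to(X,B_X)$ be a birational morphism of pairs with $B_Y=g^*B_X-K_{Y/X}$. Then $g_*\mathcal E(Y,B_Y)=\mathcal E(X,B_X)$.*

*Proof.* First let $g$ be the blow-up of a smooth connected centre $i:Z\hookrightarrow X$ of codimension $c$ that has normal crossings with $\sum D_j$. Let $E$ be the exceptional divisor and put $e=c_1(\mathcal O(E))$. Let $\nu_1,\dots,\nu_c$ be the $MU$-Chern roots of the normal bundle $\mathcal N$. We claim that, for $G(t)\in h^*(X)[[t]]$,
$$g_*G(e)=G(0)+i_*\left(\sum_j\frac{G(\nu_j)}{\nu_j\prod_{l\ne j}(\nu_l-_F\nu_j)}-\frac{G(0)}{\prod_l\nu_l}\right).\tag{3}$$
For $G=t^r$ the bracket is a symmetric power series in the $\nu_j$ over $L$, and in general it is defined by linearity. By the projection formula it suffices to prove (3) for $G=t^r$.

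For $r\ge1$, the class $e^r$ is the push-forward of $c_1(\mathcal O(-1))^{r-1}$ from $E=\mathbb P(\mathcal N)$. So (3) is Quillen's formula [Q], by which $H(c_1\mathcal O(-1))$ pushes forward to $\sum_jH(\nu_j)/\prod_{l\neq j}(\nu_l-_F\nu_j)$.

For $r=0$, the double point relation [LP] for the deformation to the normal cone gives
$$[Y]-[X]=[\mathbb P_E(\mathcal O(-1)\oplus\mathcal O)]-[\mathbb P_Z(\mathcal N\oplus\mathcal O)]$$
over $X$. By Quillen's formula, the two terms on the right are $i_*$ of
$$\sum_j\frac{\nu_j^{-1}+\bar\nu_j^{-1}}{\prod_{l\ne j}(\nu_l-_F\nu_j)}\qquad\text{and}\qquad\frac1{\prod_l\nu_l}+\sum_j\frac{\bar\nu_j^{-1}}{\prod_{l\ne j}(\nu_l-_F\nu_j)}.$$
This proves (3).

Let $D_1,\dots,D_k$ be the components containing $Z$. The factors of $\mathcal E(Y,B_Y)$ belonging to the other $D_j$ are pulled back from $X$, so we may omit these components. Put $w_l=1$ for $k<l\le c$. Then $E$ has weight $w=w_1+\dots+w_c$, and $\mathcal E(Y,B_Y)=G(e)$ for
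$$G(t)=\rho_w(t)\prod_{l\le k}\rho_{w_l}(d_l-_Ft).$$
Moreover $G(0)=\mathcal E(X,B_X)$.

The bundle $\mathcal N$ surjects onto $\bigoplus_{l\le k}\mathcal O(D_l)|_Z$, so we may take $\nu_l=d_l|_Z$ for $l\le k$. The bracket in (3) is then the value of a universal series in $A[[\nu_1,\dots,\nu_c]]$, symmetric in the last $c-k$ variables. With $x_j=\log_F\nu_j$, this series is the difference of the two sides of (1). Since $A\subset\mathcal M$, it is zero.

For general $g$, choose a common dense open set $U$ disjoint from both boundaries. By principalization, blow-ups of the above kind make the complement of $U$ a simple normal crossing divisor, over $X$ and over $Y$. Weak factorization [AKMW, Theorem 0.3.1] connects the two resulting varieties by blow-ups and blow-downs. Every intermediate variety $V$ maps to $X$, the complement $V\setminus U$ has simple normal crossings, and the centres have normal crossings with it.

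Give each $V$ the crepant pull-back of $B_X$. Its weights are log discrepancies of $(X,B_X)$, so they lie in $\Gamma$. By the first part, the push-forward of $\mathcal E(V,B_V)$ to $X$ is the same at every step. ∎

**Corollary 3.2.** *In Theorem A, the image of $\delta$ in $MU_*(S)\otimes_LR$ is killed by a finite product of the $\psi_w$. Moreover $I_K\subset\ker\varphi$.*

*Proof.* The effective divisors $K_{Y/X}$ and $K_{Y/X'}$ are linearly equivalent. The first is $g$-exceptional, so its linear system has one member, and the two are equal. After blowing up $Y$ we may assume that their support has simple normal crossings.

By Proposition 3.1 and Poincaré duality, both $[X\to S]$ and $[X'\to S]$ equal the image of $\mathcal E(Y,-K_{Y/X})$ in $MU_*(S)\otimes_L R'$. This is the first claim. For the second, take $S=\mathrm{pt}$ and use $R\subset R'$. ∎

## 4. The ring $L/I$

Put $\lambda(n)=p$ if $n>1$ is a power of the prime $p$, and $\lambda(n)=1$ otherwise. Let $s_n$ be the Chern number given by the $n$-th power sum of the Chern roots. By the theorem of Milnor and Novikov, $s_n$ identifies the indecomposables of $L$ in degree $n$ with $\lambda(n+1)\mathbb Z$.

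**Lemma 4.1.** *For $1\le n\le4$ we have $s_n(a_n)=-\lambda(n)\lambda(n+1)$.*

*Proof.* The genus with $\Phi=x^{-1}(1+\varepsilon x^n)$, where $\varepsilon^2=0$, is $\varepsilon s_n$ on $L_n$ and zero in the other positive degrees. Put $\theta=1+(-1)^n$. Then
$$\xi=x^{-2}(1+\varepsilon\theta x^n),\qquad \eta=-x^{-3}\big(1+\varepsilon(\theta-n)x^n\big),\qquad \eta^2-\xi^3=-\varepsilon(2n+\theta)x^{n-6}.$$
So (2) gives $s_n(a_n)=-(2n+\theta)$. For $n=1,2,3,4$ this is $-2,-6,-6,-10$. ∎

**Lemma 4.2.** *For $n\ge5$ we have $\lambda(n)\lambda(n+1)\in s_n(I_n)$.*

*Proof.* We use some of the flops considered by Totaro [T]. Let $Z=\mathbb P^i\times\mathbb P^j$ with $i+j=n-3$. Let $W=\mathcal O(1,0)\oplus\mathcal O(0,1)$, with Chern roots $\alpha,\beta\in H^2(Z)$. The fibrewise projective cone over $\mathbb P(W)\times\mathbb P^1$ has the two small resolutions
$$X_+=\mathbb P_{\mathbb P(W)}\big(\mathcal O(-1)\otimes\mathbb C^2\oplus\mathcal O\big),\qquad X_-=\mathbb P_{Z\times\mathbb P^1}\big(W\otimes\mathcal O(-1)\oplus\mathcal O\big).$$

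We compute $s_n$ by fibrewise torus localization. Give $\mathbb C^2$ weights $\gamma_1,\gamma_2$, which are set to $0$ at the end. The fixed points at infinity contribute equally to $X_+$ and $X_-$. The remaining tangent weights are:

* on $X_+$, the triple $(\beta-\alpha,\alpha+\gamma_1,\alpha+\gamma_2)$ and its image under $\alpha\leftrightarrow\beta$;
* on $X_-$, the triple $(\gamma_2-\gamma_1,\alpha+\gamma_1,\beta+\gamma_1)$ and its image under $\gamma_1\leftrightarrow\gamma_2$.

Put $l=n-1$. Then $e_i:=s_n(X_+)-s_n(X_-)$ is the coefficient of $\alpha^i\beta^j$ in
$$\frac{(\beta-\alpha)^l}{\alpha^2}+\frac{(\alpha-\beta)^l}{\beta^2}-2\,\frac{\alpha^{l-1}-\beta^{l-1}}{\alpha-\beta}+(\partial_\alpha+\partial_\beta)\Big(\frac{\alpha^l}\beta+\frac{\beta^l}\alpha\Big).$$
That is,
$$e_i=(-1)^i\binom l{i+2}+(-1)^{l+i}\binom li-2\qquad(0\le i\le l-2).$$

Fix a prime $p$ and let $\mathfrak d\subset\mathbb Z_{(p)}$ be the ideal generated by the $e_i$. We must show that $p\in\mathfrak d$ if $n$ or $n+1$ is a power of $p$, and that $1\in\mathfrak d$ otherwise. Let $N$ be the odd member and $N'$ the even member of $\{n,n+1\}$. For either parity of $l$ one finds $e_0=N(N'-4)/2$.

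*The case $p=2$.* Here $e_i\equiv\binom{n+1}{i+2}\pmod 2$. Let $2^k$ be the exact power of $2$ dividing $N'$. If $N'\ne2^k$, then $e_{2^k-2}$ is odd. If $N'=2^k$, then $k\ge3$ and $e_0$ has valuation $1$.

*The case of odd $p$.* We first show $N\in\mathfrak d$. If $l$ is even, then $3e_1+(l-2)e_0=-4N$. If $l$ is odd, then
$$e_0=\frac{N(l-3)}2,\qquad e_2=-N+\frac{l(l-5)}{12}\,e_0 .$$
Use the first formula if $p\nmid l-3$. If $p\mid l-3$, then $l(l-5)/12\in\mathbb Z_{(p)}$ and the second applies.

This settles the cases $p\nmid N$ and $N=p$. For the rest, put
$$H(t)=(1+(-1)^lt^2)(1-t)^{l+1},$$
which is $(1+t^2)(1-t)^N$ for even $l$ and $(1+t)(1-t)^N$ for odd $l$. Its coefficients in degrees $3,\dots,l$ are the differences $e_{i+1}-e_i$, so they lie in $\mathfrak d$. Write $N=p^kr$ with $k\ge1$ and $p\nmid r$.

* If $r>1$, the coefficient of $t^{p^k}$ is congruent to $-r$ modulo $p$, so it is a unit.
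* If $r=1$ and $k\ge2$, the coefficient of $t^{p^{k-1}}$ has valuation $1$. Indeed, $\binom{p^k}{p^{k-1}}$ has valuation $1$, while $p^k$ divides $\binom{p^k}{s}$ whenever $p\nmid s$. ∎

We need two degenerate genera $\chi_1,\chi_2:L\to\mathbb Q$. Their values follow directly from the definitions.

| genus | $\Phi$ | $(a_1,a_2,a_3,a_4)$ | projective spaces |
|---|---|---|---|
| $\chi_1$ | $e^x/x$ | $(-2,-1,0,0)$ | $\chi_1(\mathbb P^n)=(n+1)^n/n!$ |
| $\chi_2$ | $1/\sinh x$ | $(0,1,0,0)$ | $\chi_2(\mathbb P^{2r})=\binom{2r}r(-4)^{-r}$ |

Both kill $\ker\varphi$, and hence $I$, because they are coefficientwise limits of specializations of $\varphi$. To see this, degenerate the lattice so that $\sigma(x)$ tends to $x$ or to $e^{-x^2/6}\sinh x$. Then $\Phi_1$ tends to $e^{\kappa x}(x^{-1}+z^{-1})$ or to $e^{(\kappa-z/3)x}(\coth x+\coth z)$. Take $\kappa=1$ or $\kappa=z/3-1$ respectively, and let $z\to+\infty$.

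Evaluating $s_2$ and $\chi_1$ on $a_2$ also gives
$$a_2=2\big([\mathbb P^1]^2-[\mathbb P^2]\big).\tag{4}$$

Fix a prime $p$. Define an integer $d$ and a graded polynomial ring $P$ by
$$d=1,\quad P=\mathbb Z_{(p)}[b_2,a_3,b_4]\quad(p\text{ odd});\qquad\quad d=2,\quad P=\mathbb Z_{(2)}[a_1,a_3,a_4]\quad(p=2).$$
Put $y_k=[\mathbb P^{dp^k}]$ for $k\geq0$. For $r=\sum r_kp^k$ written in base $p$, put $m_r=\prod y_k^{r_k}$. It has degree $dr$.

**Proposition 4.3.** *The map $(L/I)_{(p)}\to R_{(p)}$ is an isomorphism, and $R_{(p)}$ is a free $P$-module with basis $m_0,m_1,m_2,\dots$.*

*Proof.* Let $\bar R$ be the quotient of $(L/I)_{(p)}$ by the three generators of $P$. By Lemmas 4.1 and 4.2, the indecomposables of $\bar R$ in each degree $n\ne d$ are killed by $\lambda(n)$. For $n=dp^k$, the number $s_n(\mathbb P^n)=n+1$ is prime to $p$. Hence the $y_k$ generate $\bar R$, and $py_{k+1}$ is decomposable for every $k\ge0$.

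We show by induction on $k$ that $y_k^p\in\mathbb Z_{(p)}\,y_{k+1}$ in $\bar R$. Consider a monomial in $y_0,\dots,y_k$ of degree $dp^{k+1}$. By the inductive hypothesis, it is a multiple of one in which $y_0,\dots,y_{k-1}$ have exponents less than $p$. The only such monomial is $y_k^p$. Thus
$$py_{k+1}=c\,y_k^p\qquad\text{for some }c\in\mathbb Z_{(p)}.$$
By the table, $\chi_d$ factors through $\bar R$. The $p$-adic valuation $\ell_k$ of $\chi_d(y_k)$ is $-(p^k-1)/(p-1)$ for odd $p$, and $1-2^{k+1}$ for $p=2$. In both cases $1+\ell_{k+1}=p\ell_k$. So $c$ is a unit, which completes the induction.

It follows that the $m_r$ span $\bar R$. By induction on the degree, they span $(L/I)_{(p)}$ over $P$. We obtain graded surjections
$$\bigoplus_{r\ge0}P\cdot m_r\longrightarrow(L/I)_{(p)}\longrightarrow R_{(p)},$$
where the source is the free $P$-module on the $m_r$. Its Poincaré series is $\prod_{i=1}^4(1-t^i)^{-1}$. By Lemma 2.1, the target has at least this rank in every degree. So both maps are isomorphisms. ∎

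**Proof of Theorem B.** Corollary 3.2 gives $I\subset I_K\subset\ker\varphi$. By Proposition 4.3, the outer two ideals agree at every prime. ∎

From now on $R=L/I$.

## 5. Cancelling the denominators

For a prime $p$, let $v_i\in L$ be the coefficient of $u^{p^i}$ in the $p$-series of $F$, so that $v_0=p$. Put $I_{p,k}=(v_0,\dots,v_{k-1})$, with $I_{p,0}=0$. An $L$-algebra $A$ is *Landweber exact* if $v_k$ acts injectively on $A/I_{p,k}A$ for all $p$ and $k$.

We use two theorems of Landweber [La].

* If $S$ is a finite complex, then $MU_*(S)$ has a finite filtration by submodules whose quotients are shifts of modules $L/I_{p,k}$.
* If $A$ is Landweber exact, then $-\otimes_LA$ is exact on $MU_*MU$-comodules. In particular $MU_*(-)\otimes_LA$ is a homology theory.

By Lemma 2.1, heights over $R$ can be read off from $C$. In positive characteristic, a smooth fibre has height $1$ or $2$, and a nodal fibre has height $1$. A cuspidal fibre, where $c_4=\Delta=0$, has infinite height.

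Throughout this section $\psi$ denotes an arbitrary finite product of the $\psi_w$.

**Lemma 5.1.** *For every prime $p$, the sequence $p,v_1,\Delta\psi$ is regular on $R$, and $\psi$ acts injectively on $R$, $R/p$ and $R/(p,v_1)$.*

*Proof.* Since $R$ is a domain of characteristic $0$, both $p$ and $\psi$ act injectively on it. By Proposition 4.3, $R/p$ is free over $\bar P=P/p$, a polynomial ring in three variables over $\mathbb F_p$.

Modulo $p$, the marked cubic $C$ descends to $\bar P$:
$$\eta^2+a_3\eta=\xi^3+\tfrac{b_2}4\xi^2+\tfrac{b_4}2\xi\quad(p\text{ odd}),\qquad\quad \eta^2+a_1\xi\eta+a_3\eta=\xi^3+a_4\xi\quad(p=2).$$
For odd $p$ we substituted $\eta-a_1\xi/2$ for $\eta$. For $p=2$ we used (4). The classes of $v_1$, $\Delta$ and $\psi$ modulo $p$ are unchanged by this substitution, and $v_1 \bmod p$ is invariant under strict isomorphisms. So these three classes lie in $\bar P$.

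Consider the locus $\Sigma=\{v_1=\Delta\psi=0\}$ in $\mathbb A^3$ over $\overline{\mathbb F}_p$. At a point of $\Sigma$ there are two possibilities.

* The cubic is supersingular, and the marked point is torsion of bounded order.
* The cubic is isomorphic to $\eta^2=\xi^3$. The marked point is then the cusp or, after scaling, the point $(1,1)$.

So only finitely many marked cubics occur, up to changes of Weierstrass coordinates.

A coordinate change fixing $(0,0)$ is a scaling composed with $\eta\mapsto\eta+s\xi$. To preserve the displayed form it must have $s=0$ for odd $p$, and $s(s+a_1)=0$ for $p=2$. Hence $\Sigma$ is a finite union of $\mathbb G_m$-orbits, and $\dim\Sigma\le1$.

Therefore $v_1$ and $\Delta\psi$ are nonzero and coprime in the factorial ring $\bar P$. The required injectivity statements hold for $\bar P$, and so for the free $\bar P$-module $R/p$. ∎

**Lemma 5.2.** *Let $A$ be a localization of $R$ that has finite height. Then $A$ is Landweber exact. For every CW complex $S$, we have $\operatorname{Tor}_i^L(MU_*(S),A)=0$ for $i>0$, and $\psi$ acts injectively on $MU_*(S)\otimes_LA$.*

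*Proof.* The injectivity statements of Lemma 5.1 survive localization. The finite heights over $R$ are at most $2$, so $v_2$ is a unit in $A/(p,v_1)$. Hence $A$ is Landweber exact, and $\psi$ acts injectively on every $A/I_{p,k}A$, these modules being zero for $k\ge3$.

The Koszul complex shows that $\operatorname{Tor}^L_i(L/I_{p,k},A)=0$ for $i>0$. For finite $S$, Landweber's filtration therefore gives the vanishing of Tor. It also induces a finite filtration of $MU_*(S)\otimes_LA$ with quotients $A/I_{p,k}A$, so $\psi$ acts injectively. For general $S$, take the colimit over finite subcomplexes. ∎

**Proof of Theorem A.** Let $\bar\delta$ be the image of $\delta$ in $MU_*(S)\otimes_LR=MU_*(S)/I\cdot MU_*(S)$. Corollary 3.2 and Lemma 5.2 show:
$$\bar\delta\text{ vanishes over every localization of }R\text{ that has finite height.}\tag{5}$$
Apply this to $R\otimes\mathbb Q$, $R[c_4^{-1}]$ and $R[\Delta^{-1}]$. It follows that the annihilator $\mathfrak b\subset R$ of $\bar\delta$ contains a positive integer, a power of $c_4$ and a power of $\Delta$.

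*Part (1).* By Theorem B, $A$ is an $R$-algebra. If $\mathfrak bA\ne A$, then some residue field of $A$ has positive characteristic and $c_4=\Delta=0$. The height there is infinite, contrary to hypothesis. So $\mathfrak bA=A$, and the image of $\bar\delta$ is zero.

*Part (3).* Localize everything at a prime $p$. We show that $\bar\delta$ vanishes at $p$ if $M=MU_{\rm even}(S)_{(p)}$ has flat dimension at most $2$.

Tensor a flat resolution of $M$ of length $2$ with $R$. This gives a complex $K$ of flat $R$-modules in cohomological degrees $-2,-1,0$, with $H^0(K)=M\otimes_LR$. Let
$$\check C=\bigotimes_{t\in\{p,v_1,\Delta\}}\big(R\to R[t^{-1}]\big),$$
placed in degrees $0,\dots,3$. The sequence $p,v_1,\Delta$ is regular, so $\check C$ has cohomology only in degree $3$. Hence $H^0(\check C\otimes_R K)=0$.

Each of the three rings $R[t^{-1}]$ has finite height. By Lemma 5.2, the truncation $K'=\tau_{<0}K$ becomes acyclic after inverting any one $t$. So $\check C\otimes_R K'\simeq K'$, which has no cohomology in degree $1$. The triangle $K'\to K\to M\otimes_LR$ now gives
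$$H^0\big(\check C\otimes_R(M\otimes_LR)\big)=0 .$$
This group consists of the elements of $M\otimes_L R$ that vanish over all three rings $R[t^{-1}]$. By (5), $\bar\delta$ is such an element, so it is zero.

Now suppose that every integral homology class of $S$ is represented by a stably complex manifold. Then the Atiyah–Hirzebruch spectral sequence collapses. So $MU_*(S)$ has an exhaustive increasing filtration with quotients $H_i(S;\mathbb Z)\otimes L$, and its flat dimension is at most $1$. The assumption holds for torsion-free homology, because the differentials are torsion. It holds for $B(\mathbb Z^r\times\mathbb Z/m)$, whose homology is generated by tori and by products of tori with lens spaces.

*Part (2).* It remains to show that $\bar\delta$ vanishes at each prime $p>n$. The maps $f,f'$ extend to the double mapping cylinder $T$ of $X\leftarrow Y\to X'$, so we may take $S=T$. Up to homotopy, $T$ is a connected finite complex of dimension at most $2n+1$.

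The spectrum $MU_{(p)}$ is a wedge of suspensions of $BP$. So nonzero differentials in the $p$-local Atiyah–Hirzebruch spectral sequence have length at least $2p-1\ge2n+1$. None hits the column of $H_0$, so the sequence collapses. The $p$-local statement proved in part (3) now applies. ∎

## 6. K-homology and elliptic homology

**Proof of Corollary C.** Part (2) follows from Lemma 5.2 and Theorem A(1) with $A=R[\Delta^{-1}]$. Two crepant resolutions of $W$ are K-equivalent over $W$.

For part (1) we may again take $S=T$, a finite complex. Put $A=\mathbb Z[y^{\pm1},(1-y)^{-1}][[q]]$. The formula for $\mathcal{ELL}$ defines a multiplicative characteristic class of vector bundles. Its value $\epsilon$ on the trivial line bundle is a unit of $A$. Thus $\vartheta(V)=\epsilon^{-\operatorname{rk}V}\mathcal{ELL}(V)$ is a stable multiplicative class, and it defines a map
$$MU_{\rm even}(T)\to K_0(T)\otimes A,\qquad[f:V\to T]\mapsto f_*\big(\vartheta(T_V)\cap[V]_K\big).$$
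This map is linear over the corresponding genus $L\to A$.

By the product formula for $\sigma$, that genus is a specialization of $\varphi$ [T, §3], so it kills $I$. Its formal group law is obtained from the multiplicative law $u+v-uv$ by a strict change of coordinate over $A$. It therefore has height $1$ at every prime.

By Theorem A(1), the classes of $X$ and $X'$ agree in $K_0(T)\otimes A$. Multiply by $\epsilon^n$. Since $1-y$ acts injectively on $K_0(T)[y^{\pm1}]$, the equality holds in $K_0(T)[y^{\pm1}][[q]]$. This is the case $j=0$. Finally, $K_X$ and $K_{X'}$ glue to a line bundle on $T$. Capping with its $j$-th power gives the general case. ∎

**Example.** For finite $\pi$, both $\tilde H_*(B\pi;\mathbb Q)$ and $\tilde K_0(B\pi)$ vanish. So over $B\pi$ the invariants of [BL2] and [BW] contain nothing beyond the ordinary genera. The elliptic homology class contains more.

Let $p$ be odd and $\pi=(\mathbb Z/p)^2$. Let $E$ be an elliptic curve, and let $E\to B\pi$ classify the covering $p:E\to E$. Its bordism class is primitive, because $E$ is framed, and it has annihilator $(p,v_1)$ [RW]. By Landweber exactness, it generates a copy of $R[\Delta^{-1}]/(p,v_1)$ in $\mathrm{Ell}_*(B\pi)$. This ring is nonzero by Lemma 5.1. Thus the class of $E\times V\to B\pi$ records the elliptic genus of $V$ on the supersingular locus, although all Chern numbers of $E\times V$ vanish.
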